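\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\Henv}{H_{\rm env}}
\newcommand{\Heff}{H_{\rm eff}}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ran}{Ran}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Roman{hyp}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

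\title{Stability of non-Abelian topological order under coupling to gapless environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider commuting projector Hamiltonians with local topological order, such as non-Abelian quantum double and string-net models, coupled at every site to a quantum environment. The environment may be gapless and interacting, and its Hamiltonian need not be local. We show that the topological degeneracy persists below a coupling threshold which is independent of the volume and of the environment. At low energies the coupled Hamiltonian acts on a tensor product and is trivial on the topological factor, up to an error $\exp(-L^\eta)$ in the linear size $L$. Hence the low-lying spectrum consists of almost degenerate multiplets, and encoded states are preserved for stretched exponential times without error correction. The result covers unbounded couplings to massless Bose fields such as acoustic phonons. The proof is based on a polymer decomposition of the Hilbert space and a weighted pull-through estimate.
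\end{abstract}

\section{Introduction}

We study quantum spin systems with topological order which interact with an environment. The basic examples are Kitaev's quantum double models \cite{Kit} and the string-net models of Levin and Wen \cite{LW}. Their Hamiltonians are sums of commuting local projections. Their ground state energy is degenerate, and no local operator distinguishes the ground states. For this reason they have been proposed as quantum memories and, when their excitations are non-Abelian anyons, as quantum computers.

For closed systems the stability of this degeneracy is well understood. Bravyi, Hastings and Michalakis \cite{BHM,BH} proved that a weak short-range perturbation leaves the spectral gap open and splits the ground state energy by a superpolynomially small amount. This was extended to frustration-free models in \cite{MZ,NSY}. Lapa and Levin \cite{LL} obtained an exponential bound for Ising-type models with long-range perturbations. In all these results the perturbed system is again gapped, and the proofs use Lieb--Robinson bounds or convergent expansions.

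A real solid is not gapped. It carries acoustic phonons, and it may be in contact with a metal. Bonderson and Nayak \cite{BN} asked what becomes of a topological phase which is coupled, possibly everywhere in its interior, to a gapless system. They pointed out that the stability theorems do not address this question. For phonons they argued on physical grounds that the low-energy Hilbert space should factor into a topological part and a gapless part. The mathematical difficulty is that the perturbation is extensive, while the ground state energy is not isolated uniformly in the volume.

Several related results are known. Energy penalties suppress the effect of a bath in the limit of large penalty \cite{BFZ}, to second order in the coupling \cite{Mar}, or in a Markovian approximation \cite{ML}. Threshold theorems allow non-Markovian noise, but require active error correction \cite{AGP}. For non-Abelian codes, thresholds for recovery from local noise were obtained in \cite{WH,DP} and recently in \cite{KM}. Yin and Lucas \cite{YL} proved that discrete symmetry breaking can be stable without a gap. None of these works treats a topologically ordered Hamiltonian at a fixed nonzero coupling to a gapless system.

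In this paper we prove the low-energy factorization for every commuting projector Hamiltonian satisfying the topological order conditions of \cite{BHM}, in any dimension. We assume no Pauli or stabilizer structure, no anyon theory and no translation invariance. If the coupling operators are bounded, the environment is an arbitrary quantum system whose Hamiltonian is bounded from below. Our error bound is a stretched exponential. We do not prove the purely exponential bound postulated in \cite{BN}.

The proof starts from the pull-through argument of quantum field theory, see for example \cite{BFS}. If an operator lowers the unperturbed energy and almost commutes with the interaction, then it is small on low-energy states. This uses only the positivity of $H-\inf\sigma(H)$. An operator which simply removes two distant anyons is of no use here. It fails to commute with the interaction along a whole string, and in a non-Abelian model it disturbs the virtual excitations near that string.

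We therefore write the Hilbert space as a hard-core Fock space of locally creatable clusters, which we call polymers, over a core. Our annihilation operators take off the polymers, replace the core by a ground state, and put the polymers back. They commute with a local operator unless a chain of polymers links that operator to the core. Such a chain can be absorbed into a larger core. An operator valued exponential weight, in the spirit of Agmon \cite{Agm}, pays for the entropy of the chain.

The polymer decomposition is a coherent version of the clustering decoders of \cite{BHa,WH}, and the multiscale counting goes back to Fr\"ohlich and Spencer \cite{FS}. Observables dressed by a decoder appear in \cite{Con}. The use of a Peierls-type estimate in place of a gap is also the point of view of \cite{YL}.

The paper is organized as follows. In Section~\ref{sec:model} we state the results. In Section~\ref{sec:pol} we construct the polymer decomposition, and in Section~\ref{sec:cost} the weight. In Section~\ref{sec:ann} we define the annihilation operators and estimate their commutators. In Section~\ref{sec:proof} we prove the main theorem. Appendix~\ref{app:cover} contains the elementary counting estimates, and Appendix~\ref{app:bose} treats Bose fields.

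\section{Model and Statement of Results}\label{sec:model}

Let $\Lambda=(\mathbb{Z}/L\mathbb{Z})^d$ with the $\ell^\infty$ distance. We write $B(x,r)$ for closed balls and $X^r$ for the closed $r$-neighborhood of $X\subset\Lambda$. The distance to the empty set is $\infty$. Let $\HH$ be a tensor product of finite dimensional Hilbert spaces, one for each site. Fix a range $r_0$, which we take to be a power of two. Let $n_x$, $x\in\Lambda$, be commuting orthogonal projections, with $n_x$ supported in $B(x,r_0)$. We set
\[
H_0:=\sum_{x\in\Lambda}n_x,\qquad \CC:=\ker H_0,\qquad k:=\dim\CC,\qquad P_X:=\prod_{x\in X}(1-n_x).
\]
Fix $\alpha\in(0,1]$.

\begin{hyp}\label{hyp1}
We have $\CC\neq\{0\}$. If $r_0\le r\le L^\alpha$ and $A$ is supported in $B(z,r)$, then $P_{B(z,2r)}AP_{B(z,2r)}$ is a multiple of $P_{B(z,2r)}$.
\end{hyp}

\begin{remark}
By \cite[Corollary 1]{BH}, Hypothesis~\ref{hyp1} follows, for suitable $r_0$ and $\alpha$, from the conditions TQO-1 and TQO-2 of \cite{BHM}. These hold for the quantum double model of every finite group \cite{Cui} and for the Levin--Wen models \cite{QW}. We allow $n_x=0$ and one dimensional sites. Models with several projections per unit cell are thus included by refining the lattice.
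\end{remark}

The environment is given by a Hilbert space $\KK$ and a self-adjoint operator $\Henv\ge0$ in $\KK$. Both may depend on $L$. On $\HH\otimes\KK$ we study
\[
H:=H_0+\Henv+V,\qquad V:=\sum_{x\in\Lambda}\sum_{j=1}^{\nu}A_{x,j}\otimes\Phi_{x,j}.
\]
Here $A_{x,j}$ is self-adjoint, supported in $B(x,r_0)$, and $\|A_{x,j}\|\le1$. The operators $\Phi_{x,j}$ are symmetric and bounded relative to $\Henv^{1/2}$. They need not commute with each other. By the Kato--Rellich theorem $H$ is self-adjoint on $\HH\otimes D(\Henv)$ and bounded from below. We define
\[
E:=\inf\sigma(H),\qquad \Theta:=1_{[E,E+1/2]}(H).
\]
The strength $g$ of the coupling is measured as follows.

\begin{hyp}\label{hyp2}
For all $S\subset\Lambda$ and $\psi\in D(H)$,
\[
\sum_{x\in S}\sum_{j=1}^\nu\|\Phi_{x,j}\psi\|^2\le g^2\inn{\psi,(H-E+|S|)\psi}.
\]
\end{hyp}

This holds for every $\Henv$ if $\sum_j\|\Phi_{x,j}\|^2\le g^2$ for all $x$. Unbounded couplings are discussed in Proposition~\ref{prop:bose}. We write $\lambda_1\le\lambda_2\le\dots$ for the min-max values of a semibounded operator, and we omit tensor factors $1_\KK$.

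\begin{theorem}\label{thm:main}
There exist $g_0>0$, $\eta>0$ and $L_1$, depending only on $d,r_0,\nu,\alpha$, with the following property. Let $L\ge L_1$, set $\varepsilon:=\exp(-L^\eta)$, and suppose Hypothesis~\ref{hyp1} holds. Then there are a finite dimensional Hilbert space $\FF$, an isometry $U:\CC\otimes\FF\to\HH$, and a $*$-homomorphism $\pi:\LL(\CC)\to\LL(\HH)$ with $\pi(X)U=U(X\otimes1)$. They are independent of the environment and of $V$. Whenever Hypothesis~\ref{hyp2} holds with $g\le g_0$, the following is true.
\begin{itemize}
\item[(i)] If $A$ is supported in a ball of radius $r_0$, then $U^*AU\in 1_\CC\otimes\LL(\FF)$. Moreover $U^*HU=1_\CC\otimes\Heff$, where $\Heff$ is self-adjoint in $\FF\otimes\KK$.
\item[(ii)] For all $X\in\LL(\CC)$,
\begin{gather*}
\|(1-UU^*)\Theta\|\le\varepsilon,\qquad \|(U^*H-(1_\CC\otimes\Heff)U^*)\Theta\|\le\varepsilon,\\
\|[H,\pi(X)]\Theta\|\le2\varepsilon\|X\|.
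\end{gather*}
\item[(iii)] If $\lambda_n(H)<E+1/2$, then
\[
\lambda_n(H)\le\lambda_{\lceil n/k\rceil}(\Heff)\le\lambda_n(H)+2\varepsilon .
\]
If $m\ge0$ and $\lambda_{mk+1}(H)<E+1/2$, then $\lambda_{mk+k}(H)-\lambda_{mk+1}(H)\le2\varepsilon$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not assume that $H$ has a ground state. Part (iii) is informative when the low-lying spectrum is discrete, as for an environment in a finite box. It does not depend on the level spacing of the environment. Part (ii) is informative in all cases.
\end{remark}

The theorem implies that the coupled system stores quantum information.

\begin{corollary}\label{cor:mem}
Let the situation be as in Theorem~\ref{thm:main}. For all unit vectors $\psi\in\ran\Theta$ and all $t\in\mathbb{R}$,
\begin{equation}\label{eq:dyn}
\|e^{-itH}\psi-U(1_\CC\otimes e^{-it\Heff})U^*\psi\|\le(1+|t|)\varepsilon .
\end{equation}
Furthermore, there is a unit vector $\chi\in\FF\otimes\KK$ such that for all unit vectors $\xi\in\CC$,
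\[
\|e^{-itH}U(\xi\otimes\chi)-U(\xi\otimes e^{-it\Heff}\chi)\|\le4\sqrt{k}\,(1+|t|)\varepsilon .
\]
\end{corollary}

\begin{proof}
We may assume $\varepsilon\le1/2$. The bound \eqref{eq:dyn} follows from (ii) and Duhamel's formula. Fix $\psi$. There is a unit vector $e\in\CC$ such that $\chi_0:=(\langle e|\otimes1)U^*\psi$ satisfies $\|\chi_0\|^2\ge3/(4k)$. For $X=|\xi\rangle\langle e|$ we have $U(\xi\otimes\chi_0)=\pi(X)UU^*\psi$. By (ii), the vector $e^{-itH}\pi(X)UU^*\psi$ differs from $\pi(X)e^{-itH}\psi$ by at most $(1+2|t|)\varepsilon$. Now use \eqref{eq:dyn} and divide by $\|\chi_0\|$.
\end{proof}

Next we consider Bose fields. Let $\KK$ be the symmetric Fock space over a Hilbert space $\mathfrak{h}$. Let $\omega\ge0$ be self-adjoint and injective in $\mathfrak{h}$, and let $\Henv=d\Gamma(\omega)$. We write $\phi(h)=a(h)+a^*(h)$ and abbreviate $u=(x,j)$.

\begin{proposition}\label{prop:bose}
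Let $\Phi_u=\lambda\phi(h_u)$ with $\lambda\in[-1,1]$ and $h_u\in D(\omega)\cap D(\omega^{-1/2})$. Suppose that all $\inn{h_u,h_v}$ are real, and that for all $u$
\[
\inn{h_u,\omega h_u}\le1,\qquad \sum_v|\inn{\omega^{-1/2}h_u,\omega^{-1/2}h_v}|\le1 .
\]
Then Hypothesis~\ref{hyp2} holds with $g=\sqrt{11\nu}\,|\lambda|$.
\end{proposition}

\begin{remark}
For acoustic phonons place the sites at distinct points of $\mathbb{Z}^3$, and take $\omega(q)=|q|$ and $h_x(q)=c|q|^{1/2}f(q)e^{-iq\cdot x}$ in $L^2(\mathbb{R}^3)$. Here $f$ is a real, even Schwartz function. Then $\inn{\omega^{-1/2}h_x,\omega^{-1/2}h_y}$ decays rapidly in $x-y$, and the proposition applies for small $c$. It also applies to independent Ohmic or sub-Ohmic baths with an ultraviolet cutoff. It does not cover fields which induce non-summable static interactions, such as dipolar interactions in a three dimensional array.
\end{remark}

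\section{Polymer Decomposition}\label{sec:pol}

From now on we assume Hypothesis~\ref{hyp1}. Constants denoted by $C$ depend only on $d$ and $r_0$. Let $L_0$ be the largest power of two with $8L_0\le L^\alpha$. We take $L$ so large that $L_0\ge20r_0$, and we fix a unit vector $\Omega\in\CC$.

For $Y\subset X\subset\Lambda$ let $\Pi^X_Y:=P_{X\setminus Y}\prod_{y\in Y}n_y$. We write $\Pi_\sigma:=\Pi^\Lambda_\sigma$ and $\HH_\sigma:=\ran\Pi_\sigma$. We call $\sigma$ the set of excitations of a vector in $\HH_\sigma$. Thus $\HH=\bigoplus_\sigma\HH_\sigma$ and $\HH_\emptyset=\CC$.

Let $\Al(X,Y)$ be the $*$-algebra of operators which are supported in $X^{r_0}$ and commute with $n_y$ for all $y\notin Y$. We set $\Al(X):=\Al(X,X)$ and $b_x:=B(x,2r_0)$. The following facts are immediate.
\begin{itemize}
\item $\Al(X)$ and $\Al(X')$ commute if $\dist(X,X')>2r_0$.
\item Every operator supported in $B(x,r_0)$ belongs to $\Al(b_x)$.
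\item If $A\in\Al(X)$, then $\Pi^X_YAP_X\in\Al(X,Y)$. This operator maps $\HH_\tau$ to $\HH_{\tau\cup Y}$ when $\tau\cap X=\emptyset$, and its adjoint maps $\HH_{\tau\cup Y}$ to $\HH_\tau$.
\end{itemize}

\begin{lemma}\label{lem:vac}
Let $r_0\le\rho\le4L_0$, $A\in\Al(B(z,\rho))$, and $\xi,\xi'\in\ran P_{B(z,4\rho)}$. Then $\inn{\xi',A\xi}=\inn{\Omega,A\Omega}\inn{\xi',\xi}$. If $A\Omega=0$, then $A\xi=0$. If $A$ commutes with all $n_y$, then $A\xi=\inn{\Omega,A\Omega}\xi$.
\end{lemma}

\begin{proof}
The first claim is Hypothesis~\ref{hyp1} with $r=2\rho$. For the second, apply it to $A^*A$. The third follows since $A$ then preserves $\ran P_{B(z,4\rho)}$.
\end{proof}

A polymer $\gamma$ will have a radius $r_\gamma\in\{r_0,2r_0,4r_0,\dots,2L_0\}$, a nonempty support $\beta_\gamma\subset\Lambda$ with $\diam\beta_\gamma\le r_\gamma$, and a creation operator $T_\gamma$. We say that $\gamma$ is {\bf isolated} in $\sigma$ if
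\[
\beta_\gamma\subset\sigma\quad\text{and}\quad\dist(\beta_\gamma,\sigma\setminus\beta_\gamma)>8r_\gamma .
\]
A vector $\zeta\in\HH_\sigma$ is {\bf $r$-reduced} if $T_\gamma^*\zeta=0$ for all $\gamma$ which are isolated in $\sigma$ and have $r_\gamma<r$. It is {\bf reduced} if it is $4L_0$-reduced.

\begin{definition}
The polymers are defined by induction on the radius $r$. For each nonempty $\beta$ with $\diam\beta\le r$, choose an orthonormal basis of the space of $r$-reduced vectors in $\Pi_\beta\Al(\beta^r)\Omega$. Each basis vector is a {\bf polymer} $\gamma$ with radius $r$ and support $\beta$. We write it as $\Pi_\beta A\Omega$ with $A\in\Al(\beta^r)$ and set
\[
T_\gamma:=\Pi^{\beta^r}_\beta AP_{\beta^r}\in\Al(\beta^r,\beta).
\]
\end{definition}

The operators $T_\gamma,T_\gamma^*$ commute with $T_{\gamma'},T_{\gamma'}^*$ if $\dist(\beta_\gamma,\beta_{\gamma'})>8\max(r_\gamma,r_{\gamma'})$. For nested polymers we have the following relation.

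\begin{lemma}\label{lem:nest}
Suppose $\gamma$ is isolated in $\beta_{\gamma'}$ and $r_\gamma\le r_{\gamma'}$. If $\dist(\beta_{\gamma'},\tau)>8r_{\gamma'}$, then $T_\gamma^*T_{\gamma'}=\delta_{\gamma\gamma'}$ on $\HH_\tau$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:vac} with $z\in\beta_{\gamma'}$ and $\rho=2r_{\gamma'}$. If $r_\gamma<r_{\gamma'}$, then $T_\gamma^*T_{\gamma'}\Omega=0$ by definition. If the radii agree, then so do the supports. In that case $T_\gamma^*T_{\gamma'}$ commutes with all $n_y$, and its expectation in $\Omega$ is $\delta_{\gamma\gamma'}$.
\end{proof}

A set $\Gamma$ of polymers is {\bf admissible} for $\tau\subset\Lambda$, written $\Gamma\sim\tau$, if for all distinct $\gamma,\gamma'\in\Gamma$
\[
\dist(\beta_\gamma,\beta_{\gamma'})>8\min(r_\gamma,r_{\gamma'}),
\]
and $\dist(\beta_\gamma,\tau)>8r_\gamma$ for all $\gamma\in\Gamma$. Let $[\Gamma]$ be the union of the supports. Let $T_\Gamma$ be the product of the $T_\gamma$, with radii nondecreasing from left to right. Then $T_\Gamma\HH_\tau\subset\HH_{\tau\cup[\Gamma]}$ and $T_\Gamma^*\HH_{\tau\cup[\Gamma]}\subset\HH_\tau$. Moreover,
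\begin{equation}\label{eq:comp}
\Delta\sim\tau,\quad\Gamma\sim\tau\cup[\Delta]\quad\Longrightarrow\quad\Gamma\cup\Delta\sim\tau,\quad T_\Gamma T_\Delta=T_{\Gamma\cup\Delta},
\end{equation}
since $T_\gamma$ commutes with $T_\delta$ whenever $\gamma\in\Gamma$, $\delta\in\Delta$ and $r_\delta\le r_\gamma$.

\begin{lemma}\label{lem:fock}
\begin{itemize}
\item[(a)] Let $\Gamma\sim\tau$, $\Gamma'\sim\tau'$, $\xi\in\HH_\tau$ and $\xi'\in\HH_{\tau'}$. If $\tau=\tau'$, or if both $\xi$ and $\xi'$ are reduced, then $\inn{T_\Gamma\xi,T_{\Gamma'}\xi'}=\delta_{\Gamma\Gamma'}\inn{\xi,\xi'}$.
\item[(b)] Let $r\in\{r_0,2r_0,\dots,4L_0\}$. Every $\zeta\in\HH_\sigma$ is a sum of vectors $T_\Gamma\zeta_\Gamma$, where $[\Gamma]\subset\sigma$, $\Gamma\sim\sigma\setminus[\Gamma]$, and all radii in $\Gamma$ are less than $r$. Here $\zeta_\Gamma\in\HH_{\sigma\setminus[\Gamma]}\cap\Al(\sigma^{r/2})\zeta$ is $r$-reduced.
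\end{itemize}
In particular, if $\HH^{\rm red}_\tau$ denotes the space of reduced vectors in $\HH_\tau$, then
\begin{equation}\label{eq:fock}
\HH=\bigoplus_{\tau}\bigoplus_{\Gamma\sim\tau}T_\Gamma\HH_\tau^{\rm red},\qquad \HH^{\rm red}_\emptyset=\CC .
\end{equation}
\end{lemma}

\begin{proof}
(a) We may assume $\tau\cup[\Gamma]=\tau'\cup[\Gamma']=:\sigma$, and we use induction on $|\Gamma|+|\Gamma'|$. Let $\gamma$ have minimal radius in $\Gamma\cup\Gamma'$, say $\gamma\in\Gamma$. Then $\gamma$ is isolated in $\sigma$ and $T_\Gamma=T_\gamma T_{\Gamma\setminus\{\gamma\}}$.

If $\beta_\gamma\subset\tau'$, then $\tau\ne\tau'$, so $\xi'$ is reduced. The operator $T_\gamma^*$ commutes with $T_{\Gamma'}$ and annihilates $\xi'$. Hence both sides vanish.

Otherwise $\beta_\gamma$ meets the support of some $\gamma'\in\Gamma'$. By admissibility and the minimality of $r_\gamma$ it is contained in that support. Then $T_\gamma^*$ commutes with all factors to the left of $T_{\gamma'}$ in $T_{\Gamma'}$. Lemma~\ref{lem:nest} gives $T_\gamma^*T_{\Gamma'}\xi'=\delta_{\gamma\gamma'}T_{\Gamma'\setminus\{\gamma'\}}\xi'$, and the induction hypothesis applies.

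(b) For $\gamma$ isolated in $\sigma$, the restriction $Q_\gamma$ of $T_\gamma T_\gamma^*$ to $\HH_\sigma$ is an orthogonal projection. If two such polymers have disjoint supports, their projections commute. If the supports intersect and $r_\gamma\le r_{\gamma'}$, then $\beta_\gamma\subset\beta_{\gamma'}$. Thus by Lemma~\ref{lem:nest}
\begin{equation}\label{eq:overlap}
Q_\gamma Q_{\gamma'}=0\qquad\text{if }\gamma\neq\gamma'\text{ and }\beta_\gamma\cap\beta_{\gamma'}\ne\emptyset .
\end{equation}
So all $Q_\gamma$ commute. Enumerate the polymers isolated in $\sigma$ with radius less than $r$ as $\gamma_1,\gamma_2,\dots$, and write
\[
\zeta=\prod_i(1-Q_{\gamma_i})\zeta+\sum_iT_{\gamma_i}\zeta_i,\qquad\zeta_i:=T_{\gamma_i}^*\prod_{j<i}(1-Q_{\gamma_j})\zeta .
\]
The first term is $r$-reduced. Each $\zeta_i$ has fewer excitations than $\zeta$. The claim follows by induction on $|\sigma|$ and \eqref{eq:comp}.
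\end{proof}

The next lemma expands a local operator in polymers. It is essential that the coefficients do not depend on the vector on which the operator acts.

\begin{lemma}\label{lem:span}
Let $A\in\Al(X,Y)$ with $Y\neq\emptyset$, and let $\max(r_0,\diam X)\le\ell\le L_0$. There are numbers $c_\Delta$, indexed by the sets $\Delta\sim\emptyset$ with $[\Delta]\subset Y$ and all radii less than $4\ell$, with the following property. If $\dist(Y,\tau)>32\ell$, then all these $\Delta$ are admissible for $\tau$, and
\[
A\xi=\sum_\Delta c_\Delta T_\Delta\xi\qquad\text{for all }\xi\in\HH_\tau .
\]
\end{lemma}

\begin{proof}
Let $r$ be the power of two with $2\ell\le r<4\ell$. Then $r\le2L_0$. Apply Lemma~\ref{lem:fock}(b) to $\zeta=\Pi_\sigma A\Omega=\Pi^X_\sigma A\Omega$ for each $\sigma\subset Y$. Every $\zeta_\Gamma$ lies in $\Al(X^{r/2})\Omega$. Put $\beta=\sigma\setminus[\Gamma]$. If $\beta=\emptyset$, then $\zeta_\Gamma$ is a multiple of $\Omega$ by Lemma~\ref{lem:vac}. Otherwise $X^{r/2}\subset\beta^r$, so $\zeta_\Gamma$ is a linear combination of vectors $T_\gamma\Omega$ with support $\beta$ and radius $r$. By \eqref{eq:comp} this proves the identity for $\xi=\Omega$. It extends to $\HH_\tau$ by Lemma~\ref{lem:vac}, applied to $A-\sum c_\Delta T_\Delta$ with $z\in Y$ and $\rho=\ell+r$.
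\end{proof}

\section{The Cost Operator}\label{sec:cost}

In this section we construct an operator $K$ which measures how hard it is to create a given vector from $\CC$. It changes by a bounded amount under a local operator, and it drops substantially when a polymer is removed.

We begin with some set functions. Fix $\theta\in(0,1/128]$ with $(64d)^\theta\le5/4$. Let $I$ be the least integer with $B(0,2^I-1)=\Lambda$. We take $L$ so large that
\begin{equation}\label{eq:large}
I+1\le L_0^\theta .
\end{equation}
Put $a:=2^\theta-1$ and $a_0:=1$. For $i\geq 1$ put $a_i:=2^{i\theta}-2^{(i-1)\theta}$ if $2^i\le2L_0$, and $a_i:=a$ otherwise. For $S\ne\emptyset$ define
\begin{gather*}
m_i(S):=\frac{|S^{2^i-1}|}{|B(0,2^i-1)|},\\
M^\circ(S):=\sum_{i=0}^I(m_i(S)-1),\qquad N(S):=\sum_{i=0}^Ia_i(m_i(S)-1).
\end{gather*}
Let $M(S):=M^\circ(S)+I+1$ and $M(\emptyset):=0$. For polymers we define
\[
G(\gamma):=\sum_{i:\,2^i\le r_\gamma}a_im_i(\beta_\gamma),\qquad G(\Delta):=\sum_{\gamma\in\Delta}G(\gamma).
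\]
The following lemma is proved in Appendix~\ref{app:cover}.

\begin{lemma}\label{lem:set}
\begin{itemize}
\item[(a)] The functions $M^\circ$ and $N$ are monotone, and subadditive on pairs of intersecting sets. Moreover $M^\circ\le N/a$, $N(b_x)\le C$, and $M(\tau\cup\{x\})-M(\tau)\le I+1$.
\item[(b)] $N(\{x,y\})\le\min\{4(2d\dist(x,y))^\theta,\,3L_0^\theta\}$.
\item[(c)] Let $\gamma$ have support $\beta$ and radius $r$. Then $r^\theta\le G(\gamma)\le r^\theta+N(\beta)$. If $S\neq\emptyset$ and $\dist(S,\beta)>8r$, then $N(S\cup\beta)\ge N(S)+G(\gamma)$. If $\dist(y,\beta)\le8r$, then $M^\circ(\beta\cup\{y\})\le CG(\gamma)$.
\item[(d)] There is a $p\ge1$, depending only on $d$, such that $\sum_{S\ni x}e^{-pM^\circ(S)}\le2$, and such that the numbers $w_x(\tau):=e^{-p(M(\tau\cup\{x\})-M(\tau))}\le1$ satisfy
\[
\sum_xw_x(\emptyset)\le1,\qquad\sum_xw_x(\tau)\le2|\tau|\quad(\tau\ne\emptyset).
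\]
\end{itemize}
\end{lemma}

\begin{definition}
A {\bf droplet} is a triple $(X,Y,D)$ with $\emptyset\ne Y\subset X$ and $D\in\Al(X,Y)$. Its {\bf size} and {\bf cost} are
\[
\ell:=\min\{L_0,\max(4r_0,\diam X)\}\qquad\text{and}\qquad8\ell^\theta+N(Y).
\]
A {\bf word} is a sequence of droplets $(X_i,Y_i,D_i)$, $1\le i\le m$, with $m\geq 0$ and $\ell_1\le\dots\le\ell_m$. Its cost is the sum of the costs of its droplets. Let $\HH_\sigma(w)$ be the span of the vectors $\Pi_\sigma D_1\cdots D_m\xi$, where $\xi\in\CC$ and the word has cost at most $w$.
\end{definition}

We have $\HH_\emptyset(0)=\CC$. For $\sigma\ne\emptyset$, the droplets $(\Lambda,\sigma,|\zeta\rangle\langle\Omega|)$ with $\zeta\in\HH_\sigma$ show that
\begin{equation}\label{eq:top}
\HH_\sigma(8L_0^\theta+N(\sigma))=\HH_\sigma .
\end{equation}
The possible costs form a discrete set. Hence there is a unique self-adjoint operator $K$ on $\HH$ with
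\[
\ran1_{(-\infty,w]}(K)=\bigoplus_\sigma\HH_\sigma(w)\qquad\text{for all }w .
\]
It commutes with all $\Pi_\sigma$ and vanishes on $\CC$.

Two droplets with sizes $\ell\le\ell'$ are called {\bf linked} if $\dist(Y,Y')\le32\ell$ or if $\ell=L_0$. A word is {\bf normal} if no two of its droplets are linked and $D_i=\Pi^{X_i}_{Y_i}D_iP_{X_i}$ for all $i$. In a normal word only the last droplet can have size $L_0$, and the set of excitations of $D_i\cdots D_m\xi$ is $Y_i\cup\dots\cup Y_m$.

\begin{lemma}\label{lem:normal}
The space $\HH_\sigma(w)$ is spanned by the vectors $D_1\cdots D_m\xi$, where $\xi\in\CC$ and the word is normal, has cost at most $w$, and satisfies $\bigcup_iY_i=\sigma$.
\end{lemma}

\begin{proof}
\underline{Step 1}: Merging. Let two droplets with sizes $\ell\le\ell'$ be linked. The pair $(X\cup X',Y\cup Y')$ has size $\ell''\le\ell'+33\ell$. By concavity, $(\ell'')^\theta-(\ell')^\theta\le(34^\theta-1)\ell^\theta\le\ell^\theta/4$. By Lemma~\ref{lem:set}(a),(b),
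\[
N(Y\cup Y')\le N(Y)+N(Y')+5\ell^\theta .
\]
Since $8/4+5\le8$, merging does not increase the total cost. Starting from any word, we merge until no two of the resulting groups are linked. To each group we assign the product of its operators, in their original order.

\underline{Step 2}: Sorting. Sort the groups by size. Suppose a group $(X,Y)$ of size $\ell$ precedes a group $(X',Y')$. Then $\ell<L_0$ and $\dist(Y,Y')>32\ell$. Consider a member of the second group which originally stood to the left of a member of the first. Its size is at most $\ell$, so its operator commutes with $\Al(X)$. Thus sorting only exchanges commuting factors, and the product is unchanged.

\underline{Step 3}: Fixing the excitations. We now have a word without linked droplets. The factor $D_i$ acts on a vector whose excitations lie in $\bigcup_{j>i}Y_j$, at distance more than $32\ell_i$ from $Y_i$. Hence we may replace $D_i$ by $D_iP_{X_i}$. The vector $\Pi_\sigma D_1\cdots D_m\xi$ vanishes unless $\sigma\subset\bigcup_iY_i$. In that case we may replace each $D_i$ by $\Pi^{X_i}_{Y_i\cap\sigma}D_iP_{X_i}$ and omit $\Pi_\sigma$, because $n_y$ with $y\in Y_i$ commutes with the other factors.

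Replace $Y_i$ by $Y_i\cap\sigma$. If this set is empty, the new $D_i$ commutes with all $n_y$. For $i<m$ it then acts as a scalar by Lemma~\ref{lem:vac}, and for $i=m$ it preserves $\CC$. In both cases it can be dropped. None of these changes increases the cost.
\end{proof}

\begin{lemma}\label{lem:remove}
\begin{itemize}
\item[(a)] If $\gamma$ is isolated in $\sigma$, then $T_\gamma^*\HH_\sigma(w)\subset\HH_{\sigma\setminus\beta_\gamma}(w-G(\gamma)/2)$.
\item[(b)] If $\sigma\ne\emptyset$, then $K=8L_0^\theta+N(\sigma)$ on $\HH_\sigma^{\rm red}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\beta=\beta_\gamma$ and $r=r_\gamma$. Let $\zeta=D_1\cdots D_m\xi$ be as in Lemma~\ref{lem:normal}. Let $i$ be the least index with $Y_i\cap\beta\neq\emptyset$. For $j<i$ we have $\dist(Y_j,\beta)>8r$.

\underline{Case 1}: $\ell_i\le r/4$. Then $Y_i\subset\beta$, and $D_i$ commutes with all $D_j$ with $j<i$. So $\zeta=D_i\zeta'$ with $\zeta'\in\HH_{\sigma\setminus Y_i}$, and $\dist(Y_i,\sigma\setminus Y_i)>32\ell_i$. By Lemma~\ref{lem:span}, $\zeta$ is a linear combination of vectors $T_\Delta\zeta'$ with $[\Delta]=Y_i$ and all radii less than $r$. The leftmost polymer $\delta$ of such a $\Delta$ is isolated in $\sigma$, and $T_\Delta\zeta'\in\ran Q_\delta$. Hence $T_\gamma^*\zeta=0$ by \eqref{eq:overlap}.

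\underline{Case 2}: $\ell_i>r/4$. For $j>i$ we have $\dist(Y_i,Y_j)>8r$, so $\beta\subset Y_i$. For $j<i$ it follows that $\dist(Y_j,\beta)>\max(8r,32\ell_j)$. Thus $T_\gamma^*$ commutes with these $D_j$. Put
\[
X':=X_i\cup\beta^r,\qquad Y':=Y_i\setminus\beta,\qquad D':=\Pi^{X'}_{Y'}T_\gamma^*D_iP_{X'} .
\]
The size $\ell'$ of $X'$ satisfies $\ell_i\le\ell'\le\ell_i+2r<9\ell_i$. If $i<m$, then $X'\subset Y_i^{5\ell_i}$, so $X'$ misses all $Y_j$ with $j>i$. Therefore
\[
T_\gamma^*\zeta=D_1\cdots D_{i-1}D'D_{i+1}\cdots D_m\xi .
\]

If $Y'=\emptyset$, we drop $D'$ as in Step 3 above, using Lemma~\ref{lem:vac} with $\rho=\ell_i+r$ when $i<m$. The cost decreases by $8\ell_i^\theta+N(\beta)\ge G(\gamma)$.

If $Y'\neq\emptyset$, then $D'$ commutes with every $D_j$ with $j>i$ and $\ell_j<\ell'$, since $\dist(X',X_j)>18\ell_i$. Moving $D'$ past these factors gives a word. By Lemma~\ref{lem:set}(c) we have $N(Y')\le N(Y_i)-G(\gamma)$. On the other hand,
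\[
8(\ell')^\theta-8\ell_i^\theta\le16\,\theta\, r\,\ell_i^{\theta-1}\le64\,\theta\, r^\theta\le G(\gamma)/2 .
\]
This proves (a).

(b) Consider a normal word with $\bigcup_iY_i=\sigma$ and cost less than $8L_0^\theta+N(\sigma)$. Its first droplet has size less than $L_0$. By Lemma~\ref{lem:span} applied to $D_1$, the vector $D_1\cdots D_m\xi$ lies in the span of the spaces $\ran Q_\delta$ with $\delta$ isolated in $\sigma$. It is therefore orthogonal to $\HH_\sigma^{\rm red}$. Now use \eqref{eq:top}.
\end{proof}

We turn these inclusions into norm estimates. Here and below, vectors may have an additional tensor factor in $\KK$.

\begin{proposition}\label{prop:K}
Let $\kappa\ge0$.
\begin{itemize}
\item[(a)] For $A\in\Al(b_x)$ we have $\|e^{\kappa K}Ae^{-\kappa K}\|\le e^{C\kappa}\|A\|$.
\item[(b)] For disjoint $\tau,S\subset\Lambda$ and $\zeta\in\HH_{\tau\cup S}$,
\[
\sum_{\Delta\sim\tau,\ [\Delta]=S}e^{\kappa G(\Delta)}\|e^{\kappa K}T_\Delta^*\zeta\|^2\le\|e^{\kappa K}\zeta\|^2 .
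\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $K_1,K_2$ be self-adjoint operators in finite dimensional spaces. Suppose $R$ maps $\ran1_{(-\infty,w]}(K_1)$ into $\ran1_{(-\infty,w]}(K_2)$ for every $w$. Then $z\mapsto e^{zK_2}Re^{-zK_1}$ is analytic and bounded for ${\rm Re}\,z\ge0$, and it has norm $\|R\|$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{eq:PL}
\|e^{\kappa K_2}Re^{-\kappa K_1}\|\le\|R\| .
\end{equation}

(a) The operator $\Pi_{\sigma'}A\Pi_\sigma$ either vanishes or equals $\Pi_{\sigma'}A\Pi^{b_x}_{\sigma\cap b_x}$. The droplet $(b_x,b_x,A\Pi^{b_x}_{\sigma\cap b_x})$ has minimal size and cost at most $C$. It can thus be put in front of any word. Now use \eqref{eq:PL} with $K_1=K$ and $K_2=K-C$.

(b) The map $R\zeta=(T_\Delta^*\zeta)_\Delta$ is a contraction by Lemma~\ref{lem:fock}(a). The operator $T_\Delta^*$ removes the polymers in order of increasing radius, and each is isolated when it is removed. By Lemma~\ref{lem:remove}(a) we may use \eqref{eq:PL} with $K_1=K$ and $K_2=\bigoplus_\Delta(K+G(\Delta)/2)$.
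\end{proof}

\section{Annihilation Operators and Commutator Estimates}\label{sec:ann}

Let $p$ be as in Lemma~\ref{lem:set}(d). The constant $\kappa\geq p/a$ will be fixed in Lemma~\ref{lem:irr}. For $\tau\subset\Lambda$ let $\FF_\tau\subset\HH$ be the span of the orthonormal vectors $T_\Gamma\Omega$ with $\Gamma\sim\tau$. By Lemma~\ref{lem:fock}(a),
\[
J_\tau:\FF_\tau\otimes\HH_\tau\to\HH,\qquad J_\tau(T_\Gamma\Omega\otimes\xi):=T_\Gamma\xi
\]
is an isometry. On $\HH_\tau$ we put $Z_\tau:=e^{-pM(\tau)/2}e^{\kappa K}$. The annihilation operator for the core $\tau$ is
\[
O_\tau:=(1\otimes Z_\tau)J_\tau^*:\HH\to\HH\otimes\HH_\tau .
\]
Explicitly,
\[
O_\tau\psi=\sum_{\Gamma\sim\tau}T_\Gamma\Omega\otimes Z_\tau\psi_{\tau,\Gamma},\qquad\psi_{\tau,\Gamma}:=\Pi_\tau T_\Gamma^*\psi .
\]
The factor $\HH_\tau$ only records what has been removed. Operators on $\HH$ act on the first factor of $\HH\otimes\HH_\tau$. With this convention,
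\begin{equation}\label{eq:lower}
H_0O_\tau=O_\tau(H_0-|\tau|),\qquad\|O_\emptyset\|\le1 .
\end{equation}
For $x\in\Lambda$ we define a seminorm by
\[
\|\psi\|_x^2:=\sum_\tau\sum_{\Gamma\sim\tau\cup b_x}e^{-pM(\tau\cup b_x)}\|e^{\kappa K}\psi_{\tau,\Gamma}\|^2 .
\]
By the monotonicity of $M$,
\begin{equation}\label{eq:semi}
\|\psi\|_x^2\le\sum_\tau w_x(\tau)\|O_\tau\psi\|^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:lip}
\|A\psi\|_x\le e^{C\kappa}\|A\|\,\|\psi\|_x\qquad\text{for }A\in\Al(b_x).
\end{equation}
To see this, collect the terms with the same $\tau\setminus b_x$. The sum of the corresponding $\Pi_\tau$ commutes with $A$, and so does $T_\Gamma^*$ for $\Gamma\sim b_x$. Then apply Proposition~\ref{prop:K}(a).

Next we single out the polymers which are affected by an operator in $\Al(b_x)$. Given $\Gamma\sim\tau$, start with $\Delta=\emptyset$. As long as some $\gamma\in\Gamma\setminus\Delta$ satisfies $\dist(\beta_\gamma,b_x\cup[\Delta])\le8r_\gamma$, add it to $\Delta$. The final set $\Delta$ depends only on $x$ and $\Gamma$. We put
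\[
Y:=b_x\cup[\Delta],\qquad s=s_x(\Gamma):=r_0+\sum_{\gamma\in\Delta}r_\gamma .
\]
By construction and \eqref{eq:comp},
\begin{equation}\label{eq:closure}
Y\subset B(x,9s),\qquad\Gamma\setminus\Delta\sim\tau\cup Y,\qquad T_\Gamma=T_{\Gamma\setminus\Delta}T_\Delta .
\end{equation}
We call $(\tau,\Gamma)$ {\bf regular} at $x$ if $20s\le L_0$ and $\dist(x,\tau)>700s$. Otherwise we call it {\bf irregular} at $x$.

\begin{lemma}\label{lem:reg}
Let $(\tau,\Gamma)$ be regular at $x$ and let $A\in\Al(b_x)$. Then $AT_\Gamma\Omega\in\FF_\tau$, and
\[
AT_\Gamma\xi=J_\tau(AT_\Gamma\Omega\otimes\xi)\qquad\text{for all }\xi\in\HH_\tau .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:closure} we have $AT_\Gamma=T_{\Gamma\setminus\Delta}AT_\Delta$, and $AT_\Delta\in\Al(B(x,10s),Y)$. Apply Lemma~\ref{lem:span} with $\ell=20s$, noting that $\dist(Y,\tau)>640s$. Together with \eqref{eq:comp} it gives
\[
AT_\Gamma\xi=\sum_{\Delta'}c_{\Delta'}T_{(\Gamma\setminus\Delta)\cup\Delta'}\,\xi,\qquad(\Gamma\setminus\Delta)\cup\Delta'\sim\tau .
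\]
This holds for $\xi\in\HH_\tau$ and for $\xi=\Omega$, with the same coefficients.
\end{proof}

The irregular terms are controlled by absorbing $\Delta$ into the core.

\begin{lemma}\label{lem:irr}
There is a $\kappa\ge p/a$, depending only on $d$ and $r_0$, such that for all $x$ and $\psi$
\[
\sum_{(\tau,\Gamma)\text{ irregular at }x}e^{s_x(\Gamma)^\theta}\|Z_\tau\psi_{\tau,\Gamma}\|^2\le C\|\psi\|_x^2 .
\]
\end{lemma}

\begin{proof}
Let $(\tau,\Gamma)$ be irregular at $x$. We use Lemma~\ref{lem:set} repeatedly. First, $s^\theta\le r_0^\theta+G(\Delta)$. Second, each step in the construction of $\Delta$ increases $M^\circ(b_x\cup[\Delta])$ by at most $CG(\gamma)$. Hence $M^\circ(Y)\le C(1+G(\Delta))$. Third,
\[
M(\tau\cup Y)-M(\tau)\le M^\circ(Y)+M(\tau\cup\{x\})-M(\tau)\le M^\circ(Y)+Cs^\theta .
\]
Indeed, if $20s>L_0$, the last bound follows from \eqref{eq:large}. Otherwise there is a $y\in\tau$ with $\dist(x,y)\le700s$, and $M(\tau\cup\{x\})-M(\tau)\le N(\{x,y\})/a\le Cs^\theta$.

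These three bounds do not involve $\kappa$. We can therefore fix $\kappa\ge p/a$ so large that
\[
e^{s^\theta}e^{-pM(\tau)}\le Ce^{-pM^\circ(Y)}e^{-pM(\tau\cup Y)}e^{\kappa G(\Delta)} .
\]
Put $S=[\Delta]$, $\tau'=\tau\cup S$ and $\Gamma'=\Gamma\setminus\Delta$. Then $\Gamma'\sim\tau'\cup b_x$ and $\psi_{\tau,\Gamma}=T_\Delta^*\psi_{\tau',\Gamma'}$. The triple $(\tau',\Gamma',\Delta)$ determines $(\tau,\Gamma)$. So the sum in the lemma is at most
\[
C\sum_{\tau'}\sum_{\Gamma'\sim\tau'\cup b_x}e^{-pM(\tau'\cup b_x)}\sum_{S\subset\tau'}e^{-pM^\circ(b_x\cup S)}\sum_{\substack{\Delta\sim\tau'\setminus S\\ [\Delta]=S}}e^{\kappa G(\Delta)}\|e^{\kappa K}T_\Delta^*\psi_{\tau',\Gamma'}\|^2 .
\]
By Proposition~\ref{prop:K}(b) the last sum is at most $\|e^{\kappa K}\psi_{\tau',\Gamma'}\|^2$. By Lemma~\ref{lem:set}(d) the remaining sum over $S$ is at most $2^{|b_x|+1}$.
\end{proof}

\begin{proposition}\label{prop:comm}
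For all $A\in\Al(b_x)$ and $\varphi,\psi\in\HH\otimes\KK$,
\[
\sum_\tau|\inn{O_\tau\varphi,(AO_\tau-O_\tau A)\psi}|\le C\|A\|\,\|\varphi\|_x\|\psi\|_x .
\]
\end{proposition}

\begin{proof}
Fix $\tau$. Let $q$ be the orthogonal projection in $\HH$ onto the span of the vectors $A'T_\Gamma\Omega$, where $A'\in\Al(b_x)$ and $(\tau,\Gamma)$ is regular at $x$. This span is invariant under the $*$-algebra $\Al(b_x)$, so $q$ commutes with $A$. By Lemma~\ref{lem:reg}, applied to $A'$ and to $A^*A'$, we have $\ran q\subset\FF_\tau$ and
\[
A^*J_\tau(v\otimes\xi)=J_\tau(A^*v\otimes\xi),\qquad v\in\ran q,\ \xi\in\HH_\tau .
\]
Taking adjoints we find $q(AO_\tau-O_\tau A)=0$. With $\overline q=1-q$ it follows that
\[
\inn{O_\tau\varphi,(AO_\tau-O_\tau A)\psi}=\inn{\overline qO_\tau\varphi,\,A\overline qO_\tau\psi-\overline qO_\tau A\psi}.
\]
Now $\overline qT_\Gamma\Omega=0$ for regular $(\tau,\Gamma)$. Hence $\|\overline qO_\tau\varphi\|^2$ is at most the sum of $\|Z_\tau\varphi_{\tau,\Gamma}\|^2$ over those $\Gamma$ for which $(\tau,\Gamma)$ is irregular. The same holds for $\psi$ and $A\psi$. The claim follows from the Cauchy--Schwarz inequality, Lemma~\ref{lem:irr} and \eqref{eq:lip}.
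\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We write $\NN(\psi)^2:=\sum_\tau\|O_\tau\psi\|^2$. The following pull-through estimate is the only place where Hypothesis~\ref{hyp2} is used.

\begin{proposition}\label{prop:pull}
There is a $g_0\in(0,1]$, depending only on $d,r_0,\nu$, with the following property. If Hypothesis~\ref{hyp2} holds with $g\le g_0$, then every unit vector $\psi\in\ran\Theta$ satisfies $\NN(\psi)\le2$ and $\NN(\Phi_{x,j}\psi)\le2$ for all $x,j$.
\end{proposition}

\begin{proof}
Define
\[
\mu:=\sup_{\psi\in\ran\Theta,\ \|\psi\|=1}\ \sum_{\tau\ne\emptyset}\inn{O_\tau\psi,(H-E+|\tau|)O_\tau\psi}.
\]
This is finite, because $O_\tau$ acts only on the finite dimensional factor and $\Henv\Theta$ is bounded. Let $\psi\in\ran\Theta$ be a unit vector. The operators $O_\tau$ commute with $\Henv$ and $\Phi_{x,j}$. Hence by \eqref{eq:lower},
\begin{equation}\label{eq:pull}
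(H-E+|\tau|)O_\tau\psi=O_\tau(H-E)\psi+\sum_{x,j}(A_{x,j}O_\tau-O_\tau A_{x,j})\Phi_{x,j}\psi .
\end{equation}
We take the inner product with $O_\tau\psi$ and sum over $\tau\ne\emptyset$.

Since $H-E\ge0$, we have $\sum_{\tau\ne\emptyset}\|O_\tau\varphi\|^2\le\mu\|\varphi\|^2$ for all $\varphi\in\ran\Theta$. The vector $(H-E)\psi$ lies in $\ran\Theta$ and has norm at most $1/2$. So the first term on the right of \eqref{eq:pull} contributes at most $\mu/2$.

For the second term we use \eqref{eq:semi} and Lemma~\ref{lem:set}(d). They give
\[
\sum_x\|\psi\|_x^2\le1+2\mu .
\]
Apply Hypothesis~\ref{hyp2} to $S=\{x:w_x(\tau)>t\}$ and integrate over $t\in(0,1)$. This yields
\[
\sum_{x,j}w_x(\tau)\|\Phi_{x,j}\varphi\|^2\le g^2\Big\langle\varphi,\Big(H-E+\sum_xw_x(\tau)\Big)\varphi\Big\rangle .
\]
For $\tau\neq\emptyset$ we use this with $\varphi=O_\tau\psi$. For $\tau=\emptyset$ we use $\|O_\emptyset\|\le1$ and take $\varphi=\psi$. By \eqref{eq:semi},
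\[
\sum_{x,j}\|\Phi_{x,j}\psi\|_x^2\le g^2(2+2\mu).
\]
Proposition~\ref{prop:comm} and the Cauchy--Schwarz inequality now give
\[
\mu\le\mu/2+C\sqrt{\nu}\,g\,(2+2\mu).
\]
If $C\sqrt\nu\,g_0\le1/8$, it follows that $\mu\le1$. Then $\NN(\psi)^2\le2$. Finally, Hypothesis~\ref{hyp2} with $S=\{x\}$ gives $\NN(\Phi_{x,j}\psi)^2\le g^2(3/2+\mu)\le4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $\Gamma\sim\emptyset$ good if $(\emptyset,\Gamma)$ is regular at every site, that is, if $20s_x(\Gamma)\le L_0$ for all $x$. Let $\FF$ be the span of the vectors $T_\Gamma\Omega$ with $\Gamma$ good. We define
\[
U(\xi\otimes T_\Gamma\Omega):=T_\Gamma\xi,\qquad\pi(X):=J_\emptyset(1\otimes X)J_\emptyset^* .
\]
Then $U$ is an isometry, $\pi$ is a $*$-homomorphism, and $\pi(X)U=U(X\otimes1)$. Both $UU^*$ and $\pi(X)$ commute with $H_0$ and $\Henv$.

\medskip\noindent\underline{Step 1}: Part (i) holds.

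By Lemma~\ref{lem:reg},
\begin{equation}\label{eq:AU}
AU(\xi\otimes v)=J_\emptyset(Av\otimes\xi),\qquad A\in\Al(b_x),\ v\in\FF,\ \xi\in\CC .
\end{equation}
Hence $U^*AU=1_\CC\otimes\hat A$, where $\hat A$ is the compression of $A$ to $\FF$. This applies in particular to $n_x$ and $A_{x,j}$. So $U^*HU=1_\CC\otimes\Heff$ with
\[
\Heff=\hat H_0+\Henv+\sum_{x,j}\hat A_{x,j}\otimes\Phi_{x,j}.
\]
This operator is self-adjoint by the Kato--Rellich theorem.

\medskip\noindent\underline{Step 2}: For all $\varphi\in\HH\otimes\KK$ we have $\|(1-UU^*)\varphi\|\le\delta\,\NN(\varphi)$, where $\delta^2=CL^de^{-(L_0/20)^\theta}$.

Let $\Pi^{\rm red}_\tau$ be the orthogonal projection onto $\HH_\tau^{\rm red}$. By \eqref{eq:fock},
\[
\|(1-UU^*)\varphi\|^2=\sum_{\Gamma\sim\emptyset\text{ not good}}\|\varphi_{\emptyset,\Gamma}\|^2+\sum_{\tau\ne\emptyset}\sum_{\Gamma\sim\tau}\|\Pi_\tau^{\rm red}\varphi_{\tau,\Gamma}\|^2 .
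\]
If $\Gamma$ is not good, then $s_x(\Gamma)>L_0/20$ for some $x$. By Lemma~\ref{lem:irr} and \eqref{eq:semi}, the first sum is at most $CL^de^{-(L_0/20)^\theta}\NN(\varphi)^2$. By Lemma~\ref{lem:remove}(b), the operator $Z_\tau^2$ acts on $\HH_\tau^{\rm red}$ as the number
\[
\exp\big(16\kappa L_0^\theta+2\kappa N(\tau)-pM(\tau)\big)\ge\exp(L_0^\theta).
\]
Here we used $M(\tau)\le L_0^\theta+N(\tau)/a$ and $\kappa\ge p/a$. So the second sum is at most $e^{-L_0^\theta}\NN(\varphi)^2$.

\medskip\noindent\underline{Step 3}: Part (ii) holds.

Set $\eta=\alpha\theta/2$. Since $L_0>L^\alpha/16$, we can choose $L_1$ so that $2\nu L^d\delta\le\varepsilon\le1/2$ for $L\ge L_1$. Let $\psi\in\ran\Theta$ be a unit vector. By Step 2 and Proposition~\ref{prop:pull},
\[
\|(1-UU^*)\psi\|\le\varepsilon,\qquad\sum_{x,j}\|\Phi_{x,j}(1-UU^*)\psi\|\le\varepsilon .
\]
On $D(H)$ we have
\begin{align*}
U^*H-(1_\CC\otimes\Heff)U^*&=U^*V(1-UU^*),\\
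[H,\pi(X)]&=[V,\pi(X)](1-UU^*).
\end{align*}
The second identity holds because $[A,\pi(X)]U=0$ for $A\in\Al(b_x)$, by \eqref{eq:AU}. The bounds in (ii) follow.

\medskip\noindent\underline{Step 4}: Part (iii) holds.

Since $1_\CC\otimes\Heff$ is a compression of $H$, the min-max principle gives
\begin{equation}\label{eq:minmax}
\lambda_n(H)\le\lambda_n(1_\CC\otimes\Heff)=\lambda_{\lceil n/k\rceil}(\Heff)\qquad\text{for all }n .
\end{equation}
Let $\lambda_n(H)<\lambda\le E+1/2$. The space $\ran1_{[E,\lambda]}(H)$ has dimension at least $n$. For a unit vector $\psi$ in it, (ii) gives $\|U^*\psi\|^2\ge3/4$ and
\[
\inn{U^*\psi,(1_\CC\otimes\Heff-\lambda)U^*\psi}\le{\rm Re}\,\inn{UU^*\psi,(H-\lambda)\psi}+\varepsilon\le\tfrac32\varepsilon .
\]
Hence $\lambda_{\lceil n/k\rceil}(\Heff)\le\lambda+2\varepsilon$. Letting $\lambda\downarrow\lambda_n(H)$ proves the first claim. For the second, use the first with $n=mk+1$ and \eqref{eq:minmax} with $n=mk+k$.
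\end{proof}

\appendix

\section{Elementary Covering Estimates}\label{app:cover}

\begin{proof}[Proof of Lemma~\ref{lem:set}]
The functions $m_i$ are monotone and subadditive, and they equal $1$ on single points. If $S$ and $S'$ intersect, their neighborhoods share a ball, so
\[
m_i(S\cup S')\le m_i(S)+m_i(S')-1 .
\]
If $\dist(S,S')>2^{i+1}-2$, the neighborhoods are disjoint and $m_i$ is additive. A ball of radius $2^i-1$ is either all of $\Lambda$ or a cube of side at least $2^i$. Therefore
\begin{equation}\label{eq:mi}
\begin{aligned}
m_i(S)&\le(1+2^{1-i}\diam S)^d,\\
m_i(\{x,y\})-1&\le\min\{1,2^{-i}d\dist(x,y)\}.
\end{aligned}
\end{equation}
Note also that $a\le a_i\le2^{i\theta}$ and $\sum_{i\le n}a_i\le2^{n\theta}$, with equality in the latter if $2^n\le2L_0$. Part (a) follows from these remarks.

(b) Let $x\ne y$, and let $n\ge0$ be minimal with $2^n\ge d\dist(x,y)$. By \eqref{eq:mi},
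\[
N(\{x,y\})\le2^{n\theta}+\sum_{i>n}2^{i\theta}2^{n-i}\le4\cdot2^{n\theta}\le4(2d\dist(x,y))^\theta .
\]
Also $N(\{x,y\})\le(2L_0)^\theta+I\le3L_0^\theta$ by \eqref{eq:large}.

(c) We have $G(\gamma)=r^\theta+\sum_{2^i\le r}a_i(m_i(\beta)-1)$, which gives the first claim. The second follows from the additivity of $m_i$ for $2^i\le r$ and its monotonicity for $2^i>r$. For the third, the terms of $M^\circ(\beta\cup\{y\})$ with $2^i\le r$ sum to at most $G(\gamma)/a$. The other terms sum to at most $C$, by \eqref{eq:mi} and $\diam(\beta\cup\{y\})\le9r$.

(d) Choose $p\ge1$ with $\sum_{n\ge1}2^{(n+2)d}e^{-pn}\le1/2$. Let $\tau\neq\emptyset$, $y\notin\tau$, and $n=\lfloor\log_2(\dist(y,\tau)+1)\rfloor\ge1$. Additivity for $i<n$ gives $M(\tau\cup\{y\})-M(\tau)\ge n$. At most $2^{(n+2)d}|\tau|$ sites $y$ have a given value of $n$. Hence
\begin{equation}\label{eq:count}
\sum_{y\notin\tau}w_y(\tau)\le|\tau|/2 ,
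\end{equation}
and $\sum_yw_y(\tau)\le2|\tau|$. Moreover $\sum_yw_y(\emptyset)=L^de^{-p(I+1)}\le1$, since $L\le2^{I+1}$.

Finally, let $z_n$ be the sum of $e^{-pM^\circ(S)}$ over all $S\ni x$ with $|S|=n$. Every such set with $n+1$ elements arises in exactly $n$ ways by adding a point to one with $n$ elements. So \eqref{eq:count} gives $nz_{n+1}\le nz_n/2$. Since $z_1=1$, we obtain $\sum_nz_n\le2$.
\end{proof}

\section{Bose Fields}\label{app:bose}

\begin{proof}[Proof of Proposition~\ref{prop:bose}]
The fields $\phi(h_u)$ are bounded relative to $\Henv^{1/2}$, since $h_u\in D(\omega^{-1/2})$. Let $\mathcal S=S\times\{1,\dots,\nu\}$ and $n=|\mathcal S|$. For $t\in\mathbb{R}^{\mathcal S}$ put $h_t=\sum_{u\in\mathcal S}t_uh_u$. For $f\in D(\omega)$ the Weyl operator $W(f)=\exp(a^*(f)-a(f))$ preserves the form domain of $H$, and
\begin{equation}\label{eq:weyl}
W(f)^*HW(f)=H+\phi(\omega f)+\inn{f,\omega f}+2\lambda\sum_vA_v\,{\rm Re}\inn{h_v,f}.
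\end{equation}

The left side is bounded from below by $E$. Take $f=-(\omega+\delta)^{-1}h_t$ and let $\delta\downarrow0$. By Schur's test, $\|\omega^{-1/2}h_t\|^2\le|t|^2$. We obtain the form inequality
\begin{equation}\label{eq:lin}
\phi(h_t)\le H-E+|t|^2+2\sum_u|t_u|\le H-E+2|t|^2+n .
\end{equation}

We now let $t$ depend on the values of the fields. Since the $\inn{h_u,h_v}$ are real, the operators $\phi(h_u)$ commute strongly. For $z\in\mathbb{R}^{\mathcal S}$ define
\[
\chi_z:=\prod_{u\in\mathcal S}(2\pi)^{-1/4}e^{-(\phi(h_u)-z_u)^2/4}.
\]
Then
\[
\int\chi_z^2\,dz=1,\qquad\int z_u\chi_z^2\,dz=\phi(h_u),\qquad\int z_u^2\chi_z^2\,dz=\phi(h_u)^2+1 .
\]
Let $\psi\in D(H)$ be a unit vector. The function $z\mapsto\chi_z\psi$ is the Fourier transform of $t\mapsto\varrho(t)^{1/2}W(ih_t)\psi$, where $\varrho$ is the centered Gaussian density with covariance $\frac14\cdot 1$. The latter function takes values in the form domain of $H$ and decays rapidly in the form norm. We apply Plancherel's theorem and \eqref{eq:weyl} with $f=ih_t$. The term linear in $t$ integrates to zero, and ${\rm Re}\inn{h_v,ih_t}=0$. Thus
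\begin{align*}
\int\|(H-E)^{1/2}\chi_z\psi\|^2dz&=\inn{\psi,(H-E)\psi}+\frac14\sum_{u\in\mathcal S}\inn{h_u,\omega h_u}\\
&\le\inn{\psi,(H-E)\psi}+\frac n4 .
\end{align*}

Take the expectation of \eqref{eq:lin} with $t=z/4$ in the vector $\chi_z\psi$, and integrate over $z$. With $F:=\sum_{u\in\mathcal S}\|\phi(h_u)\psi\|^2<\infty$ this gives
\[
\frac F4\le\inn{\psi,(H-E)\psi}+\frac n4+\frac{F+n}8+n .
\]
Hence $F\le8\inn{\psi,(H-E)\psi}+11\nu|S|$, which proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agm} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{AGP} P. Aliferis, D. Gottesman, and J. Preskill, \emph{Quantum accuracy threshold for concatenated distance-3 codes}, Quantum Inf. Comput. \textbf{6} (2006), 97--165.

\bibitem{BFS} V. Bach, J. Fr\"ohlich, and I. M. Sigal, \emph{Quantum electrodynamics of confined nonrelativistic particles}, Adv. Math. \textbf{137} (1998), 299--395.

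\bibitem{BN} P. Bonderson and C. Nayak, \emph{Quasi-topological phases of matter and topological protection}, Phys. Rev. B \textbf{87} (2013), 195451; arXiv:1212.6395.

\bibitem{BFZ} A. D. Bookatz, E. Farhi, and L. Zhou, \emph{Error suppression in Hamiltonian based quantum computation using energy penalties}, arXiv:1407.1485.

\bibitem{BHa} S. Bravyi and J. Haah, \emph{Quantum self-correction in the 3D cubic code model}, Phys. Rev. Lett. \textbf{111} (2013), 200501.

\bibitem{BH} S. Bravyi and M. B. Hastings, \emph{A short proof of stability of topological order under local perturbations}, Comm. Math. Phys. \textbf{307} (2011), 609--627; arXiv:1001.4363.

\bibitem{BHM} S. Bravyi, M. B. Hastings, and S. Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. \textbf{51} (2010), 093512.

\bibitem{Con} I. Cong et al., \emph{Enhancing detection of topological order by local error correction}, Nat. Commun. \textbf{15} (2024), 1527.

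\bibitem{Cui} S. X. Cui et al., \emph{Kitaev's quantum double model as an error correcting code}, Quantum \textbf{4} (2020), 331.

\bibitem{DP} G. Dauphinais and D. Poulin, \emph{Fault-tolerant quantum error correction for non-Abelian anyons}, Comm. Math. Phys. \textbf{355} (2017), 519--560.

\bibitem{FS} J. Fr\"ohlich and T. Spencer, \emph{The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy}, Comm. Math. Phys. \textbf{84} (1982), 87--101.

\bibitem{KM} S. W. P. Kim and M. McGinley, \emph{Mixed-state topological order and error-correction thresholds in non-Abelian codes: rigorous results}, arXiv:2607.21706.

\bibitem{Kit} A. Yu. Kitaev, \emph{Fault-tolerant quantum computation by anyons}, Ann. Physics \textbf{303} (2003), 2--30.

\bibitem{LL} M. F. Lapa and M. Levin, \emph{Stability of ground state degeneracy to long-range interactions}, arXiv:2107.11396.

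\bibitem{LW} M. A. Levin and X.-G. Wen, \emph{String-net condensation: a physical mechanism for topological phases}, Phys. Rev. B \textbf{71} (2005), 045110.

\bibitem{Mar} I. Marvian, \emph{Exponential suppression of decoherence and relaxation of quantum systems using energy penalty}, arXiv:1602.03251.

\bibitem{ML} M. Marvian and D. A. Lidar, \emph{Error suppression for Hamiltonian quantum computing in Markovian environments}, arXiv:1612.01633.

\bibitem{MZ} S. Michalakis and J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Comm. Math. Phys. \textbf{322} (2013), 277--302.

\bibitem{NSY} B. Nachtergaele, R. Sims, and A. Young, \emph{Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems}, arXiv:2102.07209.

\bibitem{QW} Y. Qiu and Z. Wang, \emph{Ground subspaces of topological phases of matter as error correcting codes}, Ann. Physics \textbf{422} (2020), 168318; arXiv:2004.11982.

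\bibitem{WH} J. R. Wootton and A. Hutter, \emph{Active error correction for Abelian and non-Abelian anyons}, arXiv:1506.00524.

\bibitem{YL} C. Yin and A. Lucas, \emph{Robust symmetry breaking in gapless quantum magnets}, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
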